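# Homological stability for moduli spaces of symplectic 4-manifolds and Kähler surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that moduli spaces of closed symplectic 4-manifolds with a framed point have homological stability with respect to blowing up, and that the same holds for compact Kähler surfaces. There is no hypothesis on the manifold, and the integral range is optimal. The main input is a connectivity theorem for the complex of disjoint $(-1)$-curves of a tamed almost complex structure. For manifolds that are neither rational nor ruled, we identify the moduli spaces with the fiberwise topological chiral homology of a single $E_4$-algebra, whose rational homology we compute.

## 1. Introduction

This paper proves an analogue of Harer's stability theorem for symplectic 4-manifolds and Kähler surfaces, with blowing up in the role of adding a handle.

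### 1.1. Moduli spaces of manifolds

Moduli spaces of surfaces have homological stability [Ha], as do those of simply connected manifolds of even dimension at least six [GRW]. In dimension four this is false. Konno and Lin [KL] showed that for every simply connected closed smooth 4-manifold, stability under connected sum with $S^2\times S^2$ or with $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ fails in each positive degree.

We consider 4-manifolds with a geometric structure instead. For a closed connected symplectic 4-manifold $X$, let $\mathcal M(X)$ be the component of the homotopy quotient
$$\{\text{symplectic forms on }X\}/\!\!/\,\mathrm{Diff}(X)$$
that contains the given form. It classifies bundles with a fiberwise symplectic form, whose cohomology class may vary. For a compact Kähler surface $X$, we let $\mathcal M(X)$ be the homotopy type of the component of the moduli stack of complex surfaces that contains $X$.

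Earlier work on the space of all symplectic forms mostly concerns its components; see [Sa] [LN]. Higher homotopy has mainly been studied in a fixed cohomology class, through symplectomorphism groups [Gr] [AM] [Mc3]. In that setting Anjos, Kędra and Pinsonnault [AKP] relate small blow-ups of $\mathbb{CP}^2$ to configuration spaces.

### 1.2. Blow-ups and charge

Kupers and Miller [KM] showed that a local construction on manifolds has homological stability on all connected open manifolds as soon as it does on $\mathbb R^n$. Blowing up resembles such a construction, with two complications. First, one may blow up points on earlier exceptional curves. Second, there need not be a preferred manifold underneath. For example, a general blow-up of $\mathbb{CP}^2$ in nine or more points can be blown down in infinitely many ways.

We call $X$ *rational or ruled* if it is obtained from $\mathbb{CP}^2$ or from an $S^2$-bundle over a surface by zero or more blow-ups. In that case we define its *charge* to be $b_2(X)-2$. Otherwise $X$ has a unique minimal model, and its charge is the number of blow-ups needed to obtain $X$ from that model. The charge is at least $-1$, is invariant under deformation, and increases by one under blowing up.

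### 1.3. Main result

Let $\mathcal M^{\rm fr}(X)$ be the moduli space in which we also choose a point of $X$ and a complex frame at that point. Blowing up near the framed point defines a stabilization map $t$. As in [KM], a map is an *$N$-equivalence* if its relative homology vanishes in degrees at most $N$.

**Theorem 1.1.** *Let $X$ be a closed connected symplectic 4-manifold or a compact Kähler surface, of charge $k$. Then*
$$t\colon \mathcal M^{\rm fr}(X)\longrightarrow \mathcal M^{\rm fr}(X\#\overline{\mathbb{CP}}{}^2)$$
*is a $k/2$-equivalence. With coefficients in $\mathbb Z[1/2]$ it is a $k$-equivalence.*

We make some remarks on this statement.

- Nothing is assumed about the fundamental group of $X$ or about the moduli space of a minimal model.
- The integral range is optimal (Remark 4.4).
- Theorem 4.1 gives a version with twisted coefficients.
- The theorem concerns all symplectic forms at once. It makes no claim about the symplectomorphism group of a fixed form.

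The geometric input is Theorem 3.1: for every tamed almost complex structure, the complex of disjoint $(-1)$-curves is $(k-2)$-connected. Its proof builds on the study of exceptional classes of minimal area by Pinsonnault [Pi] and Karshon–Kessler [KK], and is modeled on Mori's cone theorem (see [Zh] for an almost complex version). The relative spectral sequence argument follows Randal-Williams' proof for configuration spaces [RW], and the improvement after inverting 2 parallels [KM2].

### 1.4. Closed manifolds and stable homology

Without the framed point there is no natural stabilization map. We can still compare Betti numbers.

**Corollary 1.2.** *Let $X$ have charge $k$ and let $X'$ be its blow-up. Let $\mathbb F$ be a field of characteristic not 2 in which, for each of $X$ and $X'$, the Chern numbers $c_1^2$ and $c_2$ do not both vanish. Suppose that the fiber powers of the two universal families have finite Betti numbers over $\mathbb F$. Then*
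$$\dim H_i(\mathcal M(X);\mathbb F)=\dim H_i(\mathcal M(X');\mathbb F)\qquad\text{for } i<k.$$

Outside the rational and ruled cases, blowing up is indeed a local construction. Let $A=\bigsqcup_kA_k$ be the moduli space of iterated blow-ups of the open unit ball in $\mathbb C^2$, infinitely near points being allowed. It is an $E_4$-algebra for the tangential structure $\theta\colon BU(2)\to BO(4)$.

**Theorem 1.3.** *Let $Y$ be minimal and neither rational nor ruled, with universal family $\mathcal Y\to\mathcal M(Y)$. In both settings, the moduli space of the $k$-fold blow-up of $Y$ is the fiberwise topological chiral homology of $A$:*
$$\mathcal M(Y\#k\overline{\mathbb{CP}}{}^2)\simeq\int^k_{\mathcal Y\downarrow\mathcal M(Y)}A .$$

To describe the homology of $A$, we use rational vector spaces graded by charge and degree, and write $[d]$ for raising the degree by $d$. Let $x$ have charge 1 and degree 0. Define $V$, by induction on the charge, by requiring that $V[4]$ be the free Lie algebra on $(x\otimes \mathrm{Sym}(V[2]))[4]$.

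**Theorem 1.4.** *There is an isomorphism $H_*(A;\mathbb Q)\cong \mathrm{Sym}(V)$ of bigraded vector spaces. In particular the odd Betti numbers vanish, and the stable even Betti numbers begin $1,1,3,8,23$. The stable $b_{2i}$ is at least the number of rooted trees with $i$ edges.*

These Betti numbers grow at least exponentially. So, in contrast to the Madsen–Weiss theorem [MW], there are far more stable classes than polynomials in Miller–Morita–Mumford classes. We do not compute the stable homology for rational and ruled manifolds.

## 2. Moduli spaces and blow-ups

In this section we give models for the moduli spaces in which blowing up and blowing down are actual maps.

### 2.1. Stacks

By a *stack* we mean a sheaf of groupoids, or of spaces, on the site of smooth manifolds. Its realization $|F|$ is the geometric realization of its values on the extended smooth simplices. We call a map of stacks a *weak equivalence*, or *$n$-connected*, if its realization is. Homology also refers to the realization. We use the following facts.

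- **(S1)** Realization is left adjoint to the constant sheaf functor, so it preserves homotopy colimits. It also preserves finite products and sends a manifold to its homotopy type [BBP].
- **(S2)** A map that is $n$-connected, or an equivalence, on all stalks is $n$-connected, or a weak equivalence. This follows from (S1), since the constant sheaf functor preserves truncated maps.
- **(S3)** A smooth fiber bundle over $F$ realizes to a fibration with the same fiber, compatibly with base change. This follows by writing $F$ as a homotopy colimit of Euclidean spaces.
- **(S4)** A map $F\to F'$ of sheaves of sets is a weak equivalence if every section of $F'$ over a manifold $T$, with a lift near a closed set $T_0$, is concordant relative to $T_0$ to a section to which the lift extends [MW, Proposition 2.18].

We apply (S4) to structures on a fixed manifold, and then pass to homotopy quotients by diffeomorphisms.

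### 2.2. Surfaces and their curves

An almost complex structure $J$ is *tame* if some closed 2-form $\omega$ satisfies $\omega(v,Jv)>0$ for all $v\ne0$. In the symplectic setting, a *surface* means a closed connected 4-manifold with a tame $J$. In the Kähler setting it means a compact Kähler surface. Let $\mathcal M_k$ be the stack of smooth families of surfaces of charge $k$.

The forms taming a given $J$ are a convex set, and the structures tamed by a given form are a contractible one. Hence the components of $|\mathcal M_k|$ are the spaces $\mathcal M(X)$ of the introduction.

A *$(-1)$-curve* is an embedded $J$-holomorphic sphere of square $-1$. An *exceptional class* is the class of an embedded symplectic sphere of square $-1$. We need the following results.

- **(C1)** Distinct irreducible $J$-curves intersect non-negatively, and positively if they meet. A simple $J$-sphere $C$ satisfies $c_1(C)\le C^2+2$, with equality exactly when it is embedded. In a smooth family, a $(-1)$-curve extends uniquely and smoothly to nearby fibers [Gr] [Mc1].
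- **(C2)** Exceptional classes are invariant under deformation. For each tame $J$, every exceptional class is represented by a connected union of $J$-spheres with positive multiplicities [Mc1].
- **(C3)** If $X$ is neither rational nor ruled and has charge $k$, it has exactly $k$ exceptional classes, and they are pairwise orthogonal [Mc2].
- **(C4)** Every surface of positive charge contains a $(-1)$-curve. Indeed, an exceptional class of minimal area is represented by one [Pi, Lemma 1.2].

### 2.3. Blowing up and down in families

The following lemma is a form of the blow-down construction of [MP].

**Lemma 2.1.** *Let $Y$ be a closed almost complex 4-manifold that is integrable near $y$, and let $X$ be its complex blow-up at $y$. Then $X$ is tame if and only if $Y$ is.*

*Proof.* Let $E$ be the exceptional curve. Given a taming form on $Y$, add to its pullback a small multiple of a closed form that is supported near $E$ and positive on $E$. The result tames $X$.

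Conversely, let $\omega$ tame $X$. Identify $X$ near $E$ with $\mathcal O(-1)$, and the complement of $E$ with $\mathbb C^2\setminus 0$. There are a Hermitian metric $h$ on $\mathcal O(-1)$ and a $\lambda>0$ such that, for $u=\lambda\log h$, the form $dd^cu$ is the pullback of $\omega|_E$. So near $E$ we have $\omega=dd^cu+d\beta$, with $\beta$ vanishing at the points of $E$. In the Euclidean metric, $|\beta|=O(1)$ and $|d\beta|=O(|z|^{-1})$.

Choose constants so that $w=c+\delta|z|^2$, with $\delta>0$, exceeds $u+1$ on $|z|\le1$ and is less than $u-1$ on $|z|=C$. Let $\hat u$ be a regularized maximum of $u$ and $w$ for $|z|\le C$, and $u$ elsewhere. Let $\chi$ be a cutoff function equal to 0 for $|z|\le 1/2$ and to 1 for $|z|\geq 1$. The form
$$\omega_\epsilon=dd^c\big(\hat u(z/\epsilon)\big)+d\big(\chi(z/\epsilon)\beta\big)$$
is smooth near $y$ and equals $\omega$ for $|z|\ge C\epsilon$. For $|z|\le C\epsilon$, convexity of the regularized maximum gives
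$$\omega_\epsilon(v,Jv)\ge a\,\omega(v,Jv)+(1-a)\big(c'\epsilon^{-2}-O(\epsilon^{-1})\big)|v|^2 .$$
Here $c'>0$, and $a$ is a function with values in $[0,1]$ that vanishes for $|z|\le\epsilon$. Thus $\omega_\epsilon$ tames $Y$ for small $\epsilon$. ∎

Let $(M,Z)$ be either $(\mathbb C^2,0)$ or $(\mathcal O(-1),\mathbb P^1)$. A family of points, or of $(-1)$-curves, is *standard* if locally on the parameter manifold it has a smooth family of holomorphic identifications with the germ of $(M,Z)$. Standard points can be blown up in families and standard curves can be blown down. These operations are inverse to each other.

**Lemma 2.2.** *Consider a stack of surfaces with finitely many pairwise disjoint marked points, $(-1)$-curves and holomorphically embedded closed balls. Requiring one of the points or curves to be standard does not change its weak homotopy type. Choosing a germ of holomorphic chart at a marked point is weakly equivalent to choosing a complex frame there.*

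*Proof.* By a *chart* we mean a germ along $Z$ of an open embedding of $M$ whose derivative is complex linear at the points of $Z$. Let $\Gamma'$ be the sheaf of groups of charts $(M,Z)\to(M,Z)$, and let $\Gamma\subset\Gamma'$ consist of the holomorphic ones.

Conjugation by scaling retracts $\Gamma$ to $GL_2(\mathbb C)$. It retracts $\Gamma'$ to $GL_2(\mathbb C)$ in the case of a point, and to an extension of $PGL_2(\mathbb C)$ by $C^\infty(S^2,\mathbb C^\times)\simeq\mathbb C^\times$ in the case of a curve. So $GL_2(\mathbb C)\to\Gamma\to\Gamma'$ are weak equivalences.

In the Kähler setting everything is standard. Indeed, a smooth family is locally pulled back from a holomorphic one [Ku], in which $(-1)$-curves can be contracted simultaneously [Fu].

In the symplectic setting, charts form a $\Gamma'$-torsor over the whole stack, and holomorphic charts form a $\Gamma$-torsor over the standard substack. It therefore suffices to compare the two torsors, which we do by (S4).

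Suppose given a family of charts over $T$ that is holomorphic near $T_0$. Choose a family of taming forms. Let $J_1$ be the complex structure that the chart transports from $M$. It agrees with $J$ along the image of $Z$. On a sufficiently small neighborhood of that image, the exponential interpolation from $J$ to $J_1$ is therefore tamed. Take this neighborhood disjoint from the other markings and, near $T_0$, inside the region where $J=J_1$. Cutting off the interpolation inside it gives the required concordance. ∎

**Corollary 2.3.** *Blowing down gives a weak equivalence between surfaces of charge $k$ with $j$ marked disjoint $(-1)$-curves and surfaces of charge $k-j$ with $j$ distinct marked points. It is compatible with further markings disjoint from these.*

### 2.4. Stabilization maps

Let $B\subset\mathbb C^2$ be the closed unit ball. Let $N_k$ be the stack of surfaces $X$ of charge $k$ with a holomorphic embedding $\varphi\colon B\to X$. We write
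$$W=X\setminus\varphi(B).$$
Shrinking $\varphi$ and applying (S4) shows that we may replace $\varphi$ by its germ at 0. This remains true if we also mark curves, which are required to avoid the ball in one case and its center in the other. By Lemma 2.2, the components of $|N_k|$ are the spaces $\mathcal M^{\rm fr}(X)$.

Let $G_m$ be the manifold of pairs $(r,c)$, where $0<r<1$ and $c$ is a set of $m$ points in $\{r<|z|<1\}$. It is homotopy equivalent to the unordered configuration space of $S^3\times\mathbb R$, so $\pi_1G_m=\mathfrak S_m$. There are gluing maps
$$G_m\times N_k\to N_{k+m},\qquad (r,c;X,\varphi)\mapsto\big(\mathrm{Bl}_{\varphi(c)}X,\ \varphi(r\,\cdot)\big).$$
Gluing $(r,c)$ and then $(r',c')$ is the same as gluing $(rr',c\cup rc')$. Each gluing is covered by an open embedding of the manifolds $W$.

Fix $q$ with $|q|=3/4$. The *stabilization map* $t\colon N_k\to N_{k+1}$ is the gluing of $(1/2,\{q\})$.

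## 3. The complex of $(-1)$-curves

In this section we resolve the moduli spaces by collections of $(-1)$-curves. For an open subset $U$ of a surface, let $\mathcal E(U)$ be the simplicial complex of finite non-empty sets of disjoint $(-1)$-curves contained in $U$.

**Theorem 3.1.** *If $X$ is a surface of charge $k$, then $\mathcal E(X)$ is $(k-2)$-connected.*

By (C4) we may assume $k\ge2$. If $X$ is neither rational nor ruled, (C3) and (C4) show that $\mathcal E(X)$ is a non-empty simplex. We treat the remaining two cases separately. Throughout, $\omega$ is a taming form, and we identify $H_2$ with $H^2$.

### 3.1. Irrational ruled surfaces

Suppose $X$ is ruled over a surface of positive genus, with fiber class $F$ and blow-up classes $E_1,\dots,E_k$. The class of any sphere lies in the span of $F$ and the $E_i$. It is therefore orthogonal to $F$ and has non-positive square. The exceptional classes are the $E_i$ and the $F-E_i$, and two distinct ones are orthogonal unless their sum is $F$.

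If for some $(-1)$-curve $C$ the class $F-C$ is not that of a $(-1)$-curve, then $C$ is a cone point of $\mathcal E(X)$. Suppose there is no such curve.

Represent an exceptional class $E$ as in (C2). Since $c_1(E)=1$, some component $C$ has $c_1(C)>0$. It is not a multiple of $F$, because $\omega\cdot C\le\omega\cdot E<\omega\cdot F$. So $C^2<0$, and $C$ is a $(-1)$-curve by (C1). Let $C'$ be the $(-1)$-curve in the class $F-C$. Every other $J$-sphere is orthogonal to $C+C'$ and hence disjoint from $C\cup C'$. By connectedness, $E$ is supported on $C\cup C'$, so it is the class of $C$ or of $C'$.

Thus all $2k$ exceptional classes are vertices, and $\mathcal E(X)$ is the join of $k$ copies of $S^0$. This is $(k-2)$-connected.

### 3.2. Rational surfaces

Now let $X$ be rational, and put $n=k+1\ge3$. Then $H^2(X;\mathbb R)$ is Lorentzian of dimension $k+2$. It has a standard basis $H,E_1,\dots,E_n$, in which the canonical class is $K=-3H+\sum E_i$. The Weyl group is generated by the permutations of the $E_i$ and the reflection in $H-E_1-E_2-E_3$. It preserves $K$ and the set of exceptional classes [LL].

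The *forward cone* is the component of $\{a^2>0\}$ that contains $\omega$. If $a$ ranges over a compact subset of it, only finitely many integral classes $C$ of a given square have $|a\cdot C|$ below a given bound.

Call $a$ *admissible* if it lies in the forward cone and is positive on all $J$-spheres. By (C2) it is then positive on exceptional classes. Let $\tau(a)>0$ be its minimum on them, and call the classes attaining the minimum *$a$-minimal*.

**Lemma 3.2.** *If $a$ is admissible, then $a'=a+\tau(a)K$ lies in the closure of the forward cone.*

*Proof.* Write $\tau=\tau(a)$. Change the basis by an element of the Weyl group so that $a\cdot H$ is as small as possible and the $a\cdot E_i$ are non-increasing. Minimality gives $a\cdot H\ge a\cdot(E_1+E_2+E_3)$. Hence $a'=\nu H-\sum m_iE_i$ with
$$m_1\ge\dots\ge m_n\ge0,\qquad \nu\ge m_1+m_2+m_3 .$$
It remains to show that $a'^2\ge0$.

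Suppose first that $\sum m_i\le3\nu$. We have
$$\nu(\nu-3m_3)\ge(m_1+m_2+m_3)(m_1+m_2-2m_3)\ge m_1^2+m_2^2-m_3(m_1+m_2).$$
Therefore $\sum m_i^2\le m_1^2+m_2^2+m_3(3\nu-m_1-m_2)\le\nu^2$.

Suppose instead that $\sum m_i>3\nu$, that is, $a'\cdot K>0$. Then $n\ge10$, so $K^2<0$. It follows that $a'^2=a^2+2\tau\,a'\cdot K-\tau^2K^2>0$. ∎

**Lemma 3.3.** *Let $a$ be admissible. Every $a$-minimal class is represented by a $(-1)$-curve. If two distinct such curves $E$ and $E'$ meet, then $a$ lies in the span of $K$ and $E+E'$.*

*Proof.* Represent an $a$-minimal class as in (C2), and take a component $C$ with $c_1(C)\ge1$. If $C^2<0$, then $C$ is a $(-1)$-curve, so $a\cdot C\ge\tau$. If $C^2\ge0$, then $C$ lies in the closure of the forward cone, and Lemma 3.2 gives $a\cdot C=a'\cdot C+\tau c_1(C)\ge\tau$. As $a$ is positive on every component, $C$ is the whole representative. This proves the first claim.

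If $E\cdot E'\geq1$, then $E+E'$ is a non-zero class of non-negative square orthogonal to $a'$. In a Lorentzian space, two orthogonal vectors of non-negative square are linearly dependent. So $a'$ is a multiple of $E+E'$. ∎

*Proof of Theorem 3.1 for rational $X$.* Let $f\colon S^i\to\mathcal E(X)$ be a simplicial map with $0\le i\le k-2$. For a simplex $\sigma$, set
$$b_\sigma=\omega+\sum_{E\in\sigma}(\omega\cdot E)\,E .$$
This class lies in the forward cone and vanishes on the curves of $\sigma$. It satisfies $b_\sigma\cdot C\ge\omega\cdot C$ for every other irreducible $J$-curve $C$.

Define $g$ on $S^i$ by sending the barycenter of a simplex $\delta$ to $b_{f(\delta)}$ and extending affinely over the barycentric subdivision. Extend $g$ to a piecewise linear map from $D^{i+1}$ to the convex hull of these classes.

Put $a(p)=g(p)+\epsilon\omega'$, where $\epsilon>0$ is small and $\omega'$ is the class of a taming form near $\omega$. All the classes $a(p)$ are admissible. Taming classes form an open set, and $(i+1)+2<k+2$. We may therefore choose $\omega'$ so that $a(D^{i+1})$ misses the countably many planes of Lemma 3.3. Then the $a(p)$-minimal curves form a simplex for every $p$.

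By compactness there is an $\eta>0$ such that, for every $p$, the $(-1)$-curves $E$ with $a(p)\cdot E<\tau(a(p))+\eta$ form a simplex. Normalizing the weights
$$\max\{0,\ \tau(a(p))+\eta-a(p)\cdot E\}$$
defines a continuous map $h\colon D^{i+1}\to\mathcal E(X)$.

Let $p\in S^i$. Then $g(p)$ is a convex combination of the $b_{\sigma_l}$ for a chain $\sigma_0\subset\dots\subset\sigma_r$ with $f(p)\in\sigma_r$. Curves in $\sigma_0$ satisfy $a(p)\cdot E=\epsilon\,\omega'\cdot E$, while $(-1)$-curves outside $\sigma_r$ satisfy $a(p)\cdot E\ge\tau(\omega)$. For small $\epsilon$ and $\eta$ it follows that $h(p)\in\sigma_r$. So $f$ is linearly homotopic to $h|_{S^i}$, which is null-homotopic. ∎

### 3.3. Avoiding marked points

The complex $\mathcal E(W)$ can be empty in arbitrarily large charge. Nevertheless it gives a highly connected resolution of the moduli space.

Let $\mathcal S$ be a stack of surfaces with markings as in Lemma 2.2. For a finite set $I$, let $\mathcal S(I)$ be the stack in which we also choose disjoint $(-1)$-curves, indexed by $I$, that avoid the markings. Put
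$$\mathcal E\mathcal S=\operatorname*{hocolim}_{I\ne\varnothing}\mathcal S(I),$$
the homotopy colimit being over the opposite of the category of non-empty finite sets and injections. By (C1), the maps $\mathcal S(I)\to\mathcal S$ are étale. So the fiber of $\mathcal E\mathcal S\to\mathcal S$ over a germ of a family is the complex $\mathcal E$ of the complement of the markings in the central surface.

Let $P_{k,n}$ be the stack of surfaces of charge $k$ with $n$ distinct ordered points.

**Proposition 3.4.** *The maps $\mathcal EP_{k,n}\to P_{k,n}$ and $\mathcal EN_k\to N_k$ are $(k-1)$-connected.*

*Proof.* By Section 2.4, the second map is weakly equivalent to the pullback of $\mathcal EP_{k,1}\to P_{k,1}$ along the frame bundle. So it suffices to treat the first. We use induction on $k$ and then on $n$. There is nothing to prove for $k\le0$, and the case $n=0$ follows from Theorem 3.1 and (S2).

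Write the objects of $P_{k,n+1}$ as $(X,S,p)$, where $p$ is the last point. Let $\mathcal E'\subset\mathcal E''$ be the sheaves over $P_{k,n+1}$ with stalks $\mathcal E(X\setminus(S\cup p))\subset\mathcal E(X\setminus S)$. The map $\mathcal E''\to P_{k,n+1}$ is $(k-1)$-connected, by induction on $n$ and (S3). We must show that $\mathcal E'\to\mathcal E''$ is too.

Let $\mathcal L=P_{k,n}(\{1\})$ be the stack of triples $(X,S,E)$. By Corollary 2.3, the map $\mathcal E\mathcal L\to\mathcal L$ is weakly equivalent to $\mathcal EP_{k-1,n+1}\to P_{k-1,n+1}$. It is therefore $(k-2)$-connected.

Let $\mathcal U'\subset\mathcal U$ be the bundles over $\mathcal L$ with fibers $X\setminus(S\cup E)\subset X\setminus S$, which record the point $p$. Let $\mathcal K$ be the fiberwise join over $\mathcal U$ of $\mathcal U'$ and the pullback of $\mathcal E\mathcal L$. By (S1) and (S3), each homotopy fiber of $|\mathcal K|\to|\mathcal U|$ is the join of a non-empty space and a $(k-3)$-connected one. So $\mathcal K\to\mathcal U$ is $(k-1)$-connected.

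The stalk of $\mathcal K$ is contractible if $p\notin E$, and is the link of $E$ in $\mathcal E(X\setminus S)$ if $p\in E$. Its homotopy type does not change if we delete from the link all curves through $p$. After this deletion, $\mathcal K$ maps to $\mathcal E'$ by sending $\mathcal U'$ to the vertex $E$. Likewise the cone on the link, which is equivalent to $\mathcal U$, maps to $\mathcal E''$. We obtain a square
$$\begin{array}{ccc}\mathcal K&\longrightarrow&\mathcal E'\\ \downarrow&&\downarrow\\ \mathcal U&\longrightarrow&\mathcal E''.\end{array}$$
No two curves through $p$ are adjacent. Hence $\mathcal E(X\setminus S)$ is obtained from $\mathcal E(X\setminus(S\cup p))$ by coning off the link of each curve through $p$. This says that the square is a homotopy pushout on stalks over $P_{k,n+1}$. By (S1) and (S2) it realizes to a homotopy pushout, so $\mathcal E'\to\mathcal E''$ is $(k-1)$-connected. ∎

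## 4. The proof of the main theorem

In this section we prove a version of Theorem 1.1 with twisted coefficients, which the induction requires.

Fix a commutative ring $\Lambda$. Let $\mathbf W=\tilde C_*(W;\Lambda)$, a local system of chain complexes on $|N_k|$. Its homology lies in positive degrees. The embeddings of Section 2.4 give maps
$$t\colon C_*(N_k;\mathbf W^{\otimes n})\to C_*(N_{k+1};\mathbf W^{\otimes n}),$$
and we denote the cone by $R(k,n)$.

**Theorem 4.1.** *Let $\rho(k)=k$ if 2 is invertible in $\Lambda$, and $\rho(k)=k/2$ otherwise. Then $H_i(R(k,n))=0$ for all $k\in\mathbb Z$, $n\geq 0$ and $i\le\rho(k)+n$.*

Taking $n=0$ gives Theorem 1.1. Indeed, for $k\ge1$ the case $\Lambda=\mathbb Z[1/2]$ shows that $t$ is a bijection on components, so we may restrict to a single component. For $k\le0$ there is nothing to prove.

### 4.1. A spectral sequence

Write $N_k(j)$ for $N_k(\{1,\dots,j\})$. Stabilization does not affect curves in $W$, so it maps $N_k(j)$ to $N_{k+1}(j)$. Let $R_j(k,n)$ be the cone of the induced map on chains with coefficients in $\mathbf W^{\otimes n}$. Thus $R_0(k,n)=R(k,n)$.

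By Proposition 3.4, the cofiber of $\mathcal EN_k\to N_k$, with these coefficients, has homology only in degrees at least $k+n$. Take the cone of $t$ on these cofibers and filter by the number of curves. This gives a first quadrant spectral sequence with
$$E^1_{j,l}=H_l\big((R_j(k,n)\otimes\mathrm{sgn})_{h\mathfrak S_j}\big),\qquad E^\infty_{j,l}=0\ \text{ for } j+l\le k+n. \tag{1}$$

By Lemma 2.2 we may take the $j$ curves to be standard. Blowing them down and forgetting the resulting points commutes with $t$. It gives an $\mathfrak S_j$-invariant map $\pi\colon R_j(k,n)\to R(k-j,n)$.

**Proposition 4.2.** *Suppose that $H_i(R(k-j,m))=0$ for all $m$ and all $i\le c+m$. Then the homotopy fiber of $\pi$ has no homology in degrees at most $c+n+1$.*

*Proof.* Write $W_X\to W_Y$ for the blow-down. By Corollary 2.3, the map $N_k(j)\to N_{k-j}$ is weakly equivalent to a bundle whose fiber is the ordered configuration space $F_j(W_Y)$. We make three observations. Each is natural for the open embeddings given by $t$.

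(a) The map $W_X\to W_Y$ collapses $j$ oriented 2-spheres. So the fiber of $\mathbf W_X\to\mathbf W_Y$ is the constant system $\Lambda[2]^{j}$. Hence the fiber of $\mathbf W_X^{\otimes n}\to\mathbf W_Y^{\otimes n}$ is an iterated extension of systems $\mathbf W_Y^{\otimes(n-a)}[2a]$ with $a\ge1$.

(b) For a finite simple graph $\Gamma$, let $F_\Gamma$ be the space of maps from its vertices to $W_Y$ that separate adjacent vertices. For an edge $e$, the Thom isomorphism gives a cofiber sequence
$$C_*(F_{\Gamma/e})[3]\to C_*(F_\Gamma)\to C_*(F_{\Gamma\setminus e}).$$
So the fiber of $C_*(F_j(W_Y))\to C_*(W_Y)^{\otimes j}$ is an iterated extension of systems $C_*(W_Y)^{\otimes (j-a)}[3a]$ with $a\ge1$.

(c) The fiber of the augmentation $C_*(W_Y)\to\Lambda$ is $\mathbf W_Y$.

By (b) and (c), the fiber of $C_*(F_j(W_Y))\to\Lambda$ is an iterated extension of systems $\mathbf W_Y^{\otimes b}[d]$ with $b+d\ge1$. Together with (a), this shows that the fiber of $\pi$ is an iterated extension of complexes $R(k-j,m)[d]$ with $m+d\ge n+1$. Each of these has no homology in degrees at most $c+n+1$. ∎

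### 4.2. The first differential

The differential $d^1\colon E^1_{1,i}\to E^1_{0,i}$ is induced by the map $f\colon N_k(1)\to N_k$ that forgets the curve.

**Proposition 4.3.** *Suppose that $\pi\colon R_1(k,n)\to R(k-1,n)$ is injective on $H_i$. Suppose also that 2 is invertible in $\Lambda$, or that $H_{i-1}(R(k-2,n))=0$. Then $d^1\colon E^1_{1,i}\to E^1_{0,i}$ is zero.*

*Proof.* Let $s\colon N_{k-1}\to N_k(1)$ be the map that stabilizes and marks the new curve. Then $fs=t$. The map $\pi s$ only shrinks the ball, so it is homotopic to the identity.

Both $ts$ and $st$ glue in $(1/4,\{q,q/2\})$, and they differ in which of the two new curves is marked. A path exchanging $q$ and $q/2$ is a homotopy between them. It defines a map of cones $\bar s\colon R(k-1,n)\to R_1(k,n)$. By the five lemma, $\pi\bar s$ is a quasi-isomorphism. As $\pi$ is injective on $H_i$, the map $\bar s$ is surjective on $H_i$. So it suffices to show that $f\bar s$ vanishes on $H_i$.

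The map $f\bar s$ comes from a square all of whose sides are $t$. The homotopy filling the square is given by a loop in $G_2$, whose class we call $\xi\in H_1(G_2;\mathbb Z)=\mathbb Z/2$.

Write a cycle of $R(k-1,n)$ as $(b,a)$, where $a$ is an $(i-1)$-cycle on $N_{k-1}$ and $\partial b=-ta$. Its image is $(tb\pm\xi\cdot a,\ ta)$, where $\xi\cdot a$ is obtained by gluing the loop to $a$. Since $(tb,ta)$ is the boundary of $(0,b)$, the image is homologous to $(\pm\xi\cdot a,0)$.

This class is zero if 2 is invertible. Under the other hypothesis, $[a]=t[a']$ for some class $[a']$. Gluing $t$ and $\xi$ in either order gives the generator of $H_1(G_3;\mathbb Z)=\mathbb Z/2$. Hence $\xi\cdot t[a']=t(\xi\cdot[a'])$, which is zero in the cone. ∎

### 4.3. The induction

*Proof of Theorem 4.1.* We induct on $k$, for all $n$ at once. For $k<0$ the statement holds because $\mathbf W^{\otimes n}$ has no homology below degree $n$.

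Let $k\ge0$ and $i\le\rho(k)+n$. Then $E^\infty_{0,i}=0$ by (1). It suffices to show that all differentials into $E_{0,i}$ vanish.

Apply Proposition 4.2 with $j=1$ and $c=\rho(k-1)$. Since $i\le\rho(k-1)+n+1$, the map $\pi$ is injective on $H_i$. If $\rho(k)=k/2$, we also have $i-1\le\rho(k-2)+n$, so $H_{i-1}(R(k-2,n))=0$. In both cases $d^1=0$ by Proposition 4.3.

For $j\ge2$, the source of $d^j$ is a subquotient of $E^1_{j,\,i-j+1}$. By induction and Proposition 4.2, the complex $R_j(k,n)$ has no homology in degrees at most $\rho(k-j)+n$. If $\rho(k)=k/2$, then $i-j+1\le\rho(k-j)+n$, so the source is zero.

If 2 is invertible, then $i-j+1\le l$, where $l=k-j+n+1$. Only degree $l$ remains to be considered. By Proposition 4.2, the $\mathfrak S_j$-invariant map $\pi$ is injective on $H_l(R_j(k,n))$. So $\mathfrak S_j$ acts trivially on this group, and
$$E^1_{j,l}=\big(H_l(R_j(k,n))\otimes\mathrm{sgn}\big)_{\mathfrak S_j}=0. \qquad ∎$$

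**Remark 4.4.** Restrict to the blow-ups of a minimal surface that is neither rational nor ruled. Monodromy on exceptional classes gives maps $N_k\to B\mathfrak S_k$ compatible with $t$. Gluing $i$ copies of $\xi$ to a point of $N_0$ gives a class in $H_i(N_{2i};\mathbb F_2)$. Its image in $H_i(\mathfrak S_{2i};\mathbb F_2)$ is the $i$th power of the generator of $H_1(\mathfrak S_2;\mathbb F_2)$, which does not come from $\mathfrak S_{2i-1}$ [Na]. Thus $H_i(N_{2i},N_{2i-1};\mathbb F_2)\ne0$, and the range $k/2$ cannot be replaced by $(k+1)/2$.

## 5. Extending the main theorem to closed manifolds

In this section we remove the framed point. We first weaken the frame to a tangent line, using a stabilization map that is equivariant for a torus.

*Proof of Corollary 1.2.* We may assume $k\geq1$. Let $N'_k$ be the stack of surfaces with a germ of holomorphic chart $\varphi$. It is weakly equivalent to $N_k$, and $\mathbf W$ corresponds to the reduced chains on $X\setminus\varphi(0)$.

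Define $t_0\colon N_k'\to N'_{k+1}$ by blowing up $\varphi(0)$ and taking as new chart the lift of $(u,v)\mapsto\varphi(u,uv)$. As maps $N_k\to N_{k+1}'$, both $t$ and $t_0$ are given by choosing an interior point $z$ of $B$ and a germ of holomorphic chart in $\mathrm{Bl}_zB$. Any two such choices are joined by a path. So $t$ and $t_0$ are homotopic, compatibly with $\mathbf W$, and Theorem 4.1 applies to $t_0$.

The torus $U(1)^2$ acts on charts, and $t_0$ is equivariant along the automorphism $(\alpha,\beta)\mapsto(\alpha,\beta/\alpha)$. Hence Theorem 4.1 also holds for the homotopy orbits. These form the bundle $\mathbb P(X)\to\mathcal M(X)$ whose fiber is the projectivized tangent bundle of $X$. In particular the Poincaré series
$$p_n(\zeta)=\sum_i\dim H_i(\mathbb P(X);\mathbf W^{\otimes n})\,\zeta^i$$
over $\mathbb F$ agree for $X$ and $X'$ modulo $\zeta^k$.

By hypothesis, one of the classes $c_1^2$ and $c_2$ on the universal family has non-zero degree on the fibers. Capping with it splits off the top and bottom homology of the local system $C_*(X)$:
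$$C_*(X)\simeq\mathbb F\oplus\mathbf H\oplus\mathbb F[4].$$
Here $\mathbf H$ is the truncation to degrees 1, 2 and 3. The pullback of $\mathbf H$ to $\mathbb P(X)$ is $\mathbf W$, because deleting a point removes exactly the top homology.

Let $a_n$ be the Poincaré series of $H_*(\mathcal M(X);\mathbf H^{\otimes n})$. Its coefficients are finite by hypothesis, and it is divisible by $\zeta^n$. The projective bundle formula gives
$$p_n=(1+\zeta^2)\big((1+\zeta^4)a_n+a_{n+1}\big).$$
Solving these equations, we find
$$a_0=\sum_{n\ge0}\frac{(-1)^n\,p_n}{(1+\zeta^2)(1+\zeta^4)^{n+1}}.$$
So $a_0$ agrees for $X$ and $X'$ modulo $\zeta^k$. ∎

## 6. Topological chiral homology of the algebra of blow-ups

In this section we prove Theorems 1.3 and 1.4. All closed surfaces are now assumed to be neither rational nor ruled.

### 6.1. The local-to-global description

For a complex 2-manifold $U$, let $\mathrm{Bl}(U)$ be the stack of families of maps to $U$ that are, locally in the parameters, composites of blow-ups at points. It is covariant for holomorphic open embeddings and takes disjoint unions to products.

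Let $\mathcal D$ be the category, enriched in sheaves, of finite disjoint unions of open unit balls and holomorphic embeddings. Holomorphic embeddings are $\theta$-framed. By shrinking, both kinds of embeddings are weakly equivalent to configurations of points with complex frames. So the realization of $\mathcal D$ is a model for the category of $\theta$-framed 4-discs. This gives $A=|\mathrm{Bl}(\operatorname{int}B)|$ its algebra structure.

Let $\mathcal B_k$ be the stack of maps $X\to Y$ of families, with $Y$ of charge 0, that are locally composites of $k$ blow-ups at standard points.

**Proposition 6.1.** *The map $\mathcal B_k\to\mathcal M_k$ that forgets $Y$ is a weak equivalence.*

*Proof.* We induct on $k$, the case $k=0$ being trivial. For $k\ge1$ each $\mathcal E(X)$ is a non-empty simplex. By (S1) and (S2), it suffices to show that $\mathcal B_k(I)\to\mathcal M_k(I)$ is a weak equivalence for $I\ne\varnothing$, where the curves are chosen in $X$.

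By (C3), the class of a $(-1)$-curve $E\subset X$ is that of the total transform of one of the $k$ exceptional curves. By (C1), $E$ is a component of this total transform. Since $E^2=-1$, it is an exceptional curve on which no later center lies. So it is standard, and the blow-up creating it can be performed last.

Thus $\mathcal B_k(I)$ is the stack of objects $X'\to Y$ of $\mathcal B_{k-|I|}$ with distinct standard points of $X'$ indexed by $I$. If we may drop the word "standard," then the result follows from Corollary 2.3, (S3) and the inductive hypothesis.

To see that we may, we use (S4), one point at a time. Let $y$ be a family of points over $T$ that is standard near $T_0$. Let $C\subset X'$ be the exceptional locus of $X'\to Y$. Then $y$ is also standard near the closed set $T_1$ of parameters for which $y\in C$.

Germs of maps $(X',y)\to(T_yX',0)$ with identity derivative form a convex set, and so do the holomorphic ones. A partition of unity therefore gives a family of such germs that is holomorphic near $T_0\cup T_1$. Now interpolate as in Lemma 2.2. The interpolation is stationary near $T_0\cup T_1$, and elsewhere it can be supported away from $C$. It therefore descends to $Y$, where it is tame by Lemma 2.1. ∎

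*Proof of Theorem 1.3.* Let $\mathbf Y$ be the functor on $\mathcal D^{\rm op}$ that assigns to $U$ the stack of surfaces in the component of $Y$ with a holomorphic embedding of $U$. By shrinking and Lemma 2.2, $\mathbf Y(U)$ is weakly equivalent to the space of $\theta$-framed embeddings of $U$ in the fibers of $\mathcal Y$. By (S1), the bar construction $B(\mathbf Y,\mathcal D,\mathrm{Bl})$ therefore realizes to the homotopy coend defining $\int_{\mathcal Y\downarrow\mathcal M(Y)}A$; see [AF] [KM].

This bar construction maps to $\bigsqcup_k\mathcal B_k$. Its fiber over a germ of a family $X\to Y$ is the nerve of a preordered set. The elements are the germs of families of disjoint holomorphic balls in $Y$ containing all the centers, and they are ordered by inclusion. Small balls around the centers in the central fiber show that this set is non-empty and cofiltered. So its nerve is contractible. The theorem now follows from (S2) and Proposition 6.1. ∎

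### 6.2. The homology of $A$

By scaling, $A_k$ is weakly equivalent to the space $\mathcal H_k$ of $k$-fold blow-ups of $\mathbb C^2$. Let $\tilde{\mathcal H}_k$ be its $\mathfrak S_k$-cover in which the centers, possibly infinitely near, are labeled by $1,\dots,k$.

For $w\in\mathfrak S_k$, let $U_w\subset\tilde{\mathcal H}_k$ be the open set on which the centers can be blown up in the order $w(1),\dots,w(k)$. Each $U_w$ is a copy of Kleiman's variety of iterated blow-ups [Kl], whose Chow ring is studied in [Ma] for projective surfaces. So $\tilde{\mathcal H}_k$ is a smooth non-separated scheme of dimension $2k$. Non-separated models of this kind for points on a line appear in work of Petersen and Tosteson [PT].

**Lemma 6.2.** *The rational cohomology of $\mathcal H_k$ is concentrated in even degrees. Outside finitely many characteristics,*
$$\#\mathcal H_k(\mathbb F_Q)=\sum_ib_{2i}(A_k)\,Q^{2k-i}.$$

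*Proof.* The *ancestors* of a center are the centers that must be blown up before it. They form a chain. Order the centers as follows. First take the ancestors of 1, followed by 1. Then take the remaining ancestors of the least remaining label, followed by that label, and continue in this way.

The result is a permutation $w$ cut into blocks. The blocks end at the right-to-left minima of $w$, so $w$ determines them. The locus $Z_w$ on which we obtain $w$ is the closed subset of $U_w$ where every center, other than the first of its block, lies on the exceptional curve of its predecessor. It is a tower of bundles whose fibers are projective lines or blow-ups of the affine plane. So it is smooth, and by the Leray–Hirsch theorem its cohomology is generated by divisor classes.

On $U_w$, the ancestors of 1 lie in the first block of $w$, and the same holds inductively for later blocks as long as the earlier ones agree. So the sequence of block lengths is lexicographically at most that of $w$, with equality exactly on $Z_w$. These sequences therefore filter $\tilde{\mathcal H}_k$ by open sets, whose successive differences are disjoint unions of the $Z_w$.

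The Gysin sequences show that the cohomology of $\tilde{\mathcal H}_k$ is even, and that after reduction Frobenius acts on $H^{2i}$ with the single eigenvalue $Q^i$. The same holds for the $\mathfrak S_k$-invariants. The formula is then the trace formula for smooth stacks [Be]. ∎

*Proof of Theorem 1.4.* Let $F_Q(z)$ be the generating series, by charge, for the number of iterated blow-ups over $\mathbb F_Q$ supported at a given rational point. A non-trivial one consists of the blow-up of that point, followed by blow-ups supported on the exceptional curve. So
$$F_Q(z)=1+z\prod_{p\in|\mathbb P^1|}F_{Q^{\deg p}}(z^{\deg p}),$$
where the product is over closed points. This recursion determines the series $F_Q$.

Let $\mathrm{Exp}$ be the plethystic exponential, that is, the generating series of a symmetric algebra. There is a unique $f\in z\,\mathbb Z[L][[z]]$ with
$$\mathrm{Exp}(f)=1+z\,\mathrm{Exp}((1+L)f),\qquad\text{or equivalently}\qquad \mathrm{Exp}(f)=\frac1{1-z\,\mathrm{Exp}(Lf)}.$$
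The Euler product of $\mathrm{Exp}(f)$ over $\mathbb A^m$ is $\mathrm{Exp}(L^mf)$. Hence $F_Q$ is the value of $\mathrm{Exp}(f)$ at $L=Q$, and $\sum_k\#\mathcal H_k(\mathbb F_Q)z^k$ is the value of $\mathrm{Exp}(L^2f)$ there.

Let $y$ be a variable recording half the degree, and put $v(y,z)=y^{-2}f(y^{-1},y^2z)$. By Lemma 6.2,
$$\sum_{i,k}b_{2i}(A_k)\,y^iz^k=\mathrm{Exp}(v),\qquad\text{where}\qquad \mathrm{Exp}(y^2v)=\frac1{1-y^2z\,\mathrm{Exp}(yv)}.$$
By the Poincaré–Birkhoff–Witt theorem, the generating series of $V$ satisfies the second equation. It is therefore equal to $v$, which gives the isomorphism.

The part of $V$ of charge $m$ lies in degrees at least $2m-2$. Its part of degree exactly $2m-2$ involves no brackets, and satisfies the recursion that counts rooted trees with $m$ vertices. This gives the lower bound. Finally, expanding gives
$$v=z+yz^2+(2y^2+y^3)z^3+(4y^3+3y^4+y^5)z^4+(9y^4+\cdots)z^5+\cdots.$$
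So the stable Poincaré series is
$$\mathrm{Exp}(y+2y^2+5y^3+12y^4+\cdots)=1+y+3y^2+8y^3+23y^4+\cdots. \qquad ∎$$
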